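\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,lmodern}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Sc}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\inn}{\text{ in }}
\newcommand{\wh}{\widehat}
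\newcommand{\wt}{\widetilde}
\renewcommand{\d}{\mathrm d}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}

\title{Conformal invariance of three-dimensional\\ random walk loop soup clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the clusters of the random walk loop soup on $\Z^3$ have a conformally invariant scaling limit. The intensity at which two macroscopic loops become connected converges in probability to a deterministic function of the limiting Brownian loop soup, and this function commutes with every M\"obius map. Hence, at every subcritical intensity outside a countable set, the clusters converge to a M\"obius invariant family of bounded sets. On any initial interval free of exceptional intensities, these sets are the Brownian loop soup clusters.

No exact solvability is used. We rotate and refine the lattice gradually, over many scales, and pay for all the errors with an arbitrarily small increase of the intensity.
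\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The random walk loop measure on the cubic lattice \cite{LTF07} and the Brownian loop measure in space \cite{LW04} are
\begin{equation}\label{E:measures}
\mu_1=\sum_{x\in\Z^3}\sum_{n\ge2}\frac{\P_x(S_n=x)}{n}\,\mathbf P^{x,x;n},
\qquad
\mu_0=\int_{\R^3}\d x\int_0^\infty\frac{\d t}{t\,(2\pi t)^{3/2}}\,\P^{x,x;t}.
\end{equation}
Here $S$ is simple random walk, and $\mathbf P^{x,x;n}$ and $\P^{x,x;t}$ are the laws of the random walk and Brownian bridges. We identify a loop with its range, which for a lattice loop is the union of the closed edges it crosses. For $\delta>0$, let $\mu_\delta$ be the image of $\mu_1$ under $x\mapsto\delta x$. For $\delta\ge0$, the loop soup $\Lc_\delta$ is a Poisson point process of loops carrying labels in $(0,\infty)$, with intensity $\mu_\delta\otimes\mathrm{Leb}$. The loops with label at most $\alpha$ form the soup $\Lc_\delta^\alpha$ of intensity $\alpha$. We write $\Lc=\Lc_0$ for the Brownian loop soup.

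\begin{definition}[Clusters]
Let $\omega$ be a collection of subsets of $\R^3$. We write ``$A\lr B$ in $\omega$'' if there are sets $K_0=A$, $K_1,\dots,K_{n-1}\in\omega$, $K_n=B$, with $n\ge1$, such that $K_{i-1}\cap K_i\ne\varnothing$ for all $i$. On $\omega$ itself this is an equivalence relation. A \emph{cluster} is an equivalence class, or the union of its members.
\end{definition}

Throughout, $\alpha_c$ is the critical intensity for the existence of an infinite cluster \emph{on the lattice}. It satisfies $1/2\le\alpha_c<\infty$ \cite{LJL13,CS16,Lup16}.

Jego and Lupu \cite{JL26} showed that $\mu_0$ is invariant under M\"obius maps, which are the only conformal maps of space. The Brownian clusters are therefore a three-dimensional percolation model in which conformal symmetry is built in. In statistical mechanics one wants this symmetry to \emph{emerge} from a lattice that does not have it. We prove that it does for the clusters of $\Lc_\delta$.

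\smallskip
\noindent\textbf{Main difficulties and ideas.}
The convergence of macroscopic loops says little about clusters, since a lattice cluster may join two macroscopic loops through a diverging number of small ones. On the metric graph at intensity $1/2$ this does change the limit \cite{CD25,CD26}. There the effect can be analysed with the Gaussian free field. For the model \eqref{E:measures} no formula for connection probabilities is known. We do not compute the effect of the small loops. We show that it cannot remember the lattice.

The proof rests on two ideas. First, two clusters that nearly touch merge when the intensity is raised slightly, so at most intensities near-touchings are rare. By an isoperimetric inequality, connections are then essentially decided by the rough shapes of boundedly many large loops. Compactness provides two meshes $a\gg b$ for which this decision rule is almost the same, even after a small rotation or dilation. Second, if two systems of small loops make the same connections in most boxes, one can replace one by the other everywhere, at the cost of adding sparse balls and slightly thickening the larger loops. We iterate this replacement through the scales, turning the lattice a little each time. Different steps leave their errors at different scales. Since the loop soup is scale free, a single small increase of the intensity absorbs them all.

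\subsection{Main results}

Couple the soups in any way such that $\Lc_\delta\to\Lc$ in probability as $\delta\to0$ (see Section~\ref{SS:setup}). Each $\wp\in\Lc$ has a \emph{partner} $\wp_\delta$, the nearest labelled loop of $\Lc_\delta$. With the convention $\wp_0=\wp$, set
\[
T_\delta(\wp,\wp')=\inf\{\alpha>0:\wp_\delta\lr\wp'_\delta\inn\Lc_\delta^\alpha\},\qquad\delta\ge0.
\]
These thresholds record the macroscopic connections at all intensities simultaneously. Statements about a given pair $\wp,\wp'$ refer to a measurable enumeration of $\Lc$.

\begin{theorem}[Scaling limit and conformal invariance]\label{T:main}
There is a measurable function $T(\wp,\wp')=T(\wp,\wp';\Lc)\in[0,\alpha_c]$, which does not depend on the coupling, such that for all $\wp,\wp'\in\Lc$,
\[
T_\delta(\wp,\wp')\longrightarrow T(\wp,\wp';\Lc)\qquad\text{in probability as }\delta\to0.
\]
For every M\"obius map $\psi$, almost surely, $T(\psi\wp,\psi\wp';\psi\Lc)=T(\wp,\wp';\Lc)$ for all $\wp,\wp'\in\Lc$.
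\end{theorem}

Call an intensity $\alpha>0$ \emph{exceptional} if, with positive probability, $T(\wp,\wp')=\alpha$ for some $\wp,\wp'\in\Lc$. These are the atoms of countably many random variables, so the set $\Ec$ of exceptional intensities is countable.

\begin{theorem}[Convergence of clusters]\label{T:clusters}
Let $\alpha\in(0,\alpha_c)\setminus\Ec$. Almost surely, $T(\wp,\wp')\le\alpha$ defines an equivalence relation on $\Lc^\alpha$ whose classes are bounded. The family $\mathfrak C^\alpha$ of the closures of these classes has a M\"obius invariant law.

The clusters of $\Lc^\alpha_\delta$ converge in probability to $\mathfrak C^\alpha$. That is, for each $\rho>0$, with probability tending to $1$, there is a partial matching between the two families in which matched sets are within Hausdorff distance $\rho$, and in which every set of diameter larger than $\rho$ that meets $B(0,1/\rho)$ is matched.
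\end{theorem}

For $\alpha>\alpha_c$ all macroscopic loops are connected in the limit, since $T\le\alpha_c$. Our last result compares $\mathfrak C^\alpha$ with the Brownian clusters of \cite{JL26}, whose thresholds are $T_0$.

\begin{theorem}[Comparison with Brownian clusters]\label{T:brownian}
Almost surely $T\le T_0$. If $\alpha_1\le\alpha_c$ and $\Ec\cap(0,\alpha_1)=\varnothing$, then $T\wedge\alpha_1=T_0\wedge\alpha_1$ almost surely, and for every $\alpha<\alpha_1$ the family $\mathfrak C^\alpha$ consists of the closures of the clusters of $\Lc^\alpha$.
\end{theorem}

Thus either the Brownian clusters are the scaling limit at every subcritical intensity, or the macroscopic connection probabilities jump somewhere inside the subcritical phase. We do not rule out the second possibility. In particular we do not identify $T$ with $T_0\wedge\alpha_c$ unconditionally, and we do not show that a prescribed intensity, such as $1/2$, is covered by Theorem~\ref{T:clusters}.

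\begin{conjecture}
$\Ec\cap(0,\alpha_c)=\varnothing$.
\end{conjecture}

\subsection{Literature review}

\noindent\textbf{Random walk loop soup.}
Loop percolation was introduced by Le Jan and Lemaire \cite{LJL13} and studied on $\Z^d$ by Chang and Sapozhnikov \cite{CS16}. Individual loops were coupled with Brownian loops in \cite{LTF07,SS18,Qia26}. In the plane, convergence of cluster boundaries was proved with a cutoff on small loops in \cite{BCL16}, and without it in \cite{Lup19} by means of the free field and of conformal loop ensembles. On $\Z^3$, Gao \cite{Gao26} obtained capacity and one-arm estimates at intensities where small loops alone do not cross annuli. Proposition~\ref{P:sub} shows that this condition holds for all $\alpha<\alpha_c$.

\medskip
\noindent\textbf{Brownian loop soup.}
The phase transition of $\Lc^\alpha$ was established in \cite{JL26}, and the one-arm exponent in \cite{JL26,CD25}. Gao \cite{Gao26} proved that the various thresholds of \cite{JL26} agree and expressed the dimension of the clusters through this exponent. Whether the exponent has jumps is left open there.

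\medskip
\noindent\textbf{Metric graph loop soup.}
Werner \cite{Wer21} conjectured that, at intensity $1/2$, the three-dimensional metric graph clusters converge to the Brownian clusters. Cai and Ding \cite{CD25,CD26} proved that they have a conformally invariant limit, but that it is strictly coarser and is not a function of the Brownian loops. Their proof uses the coupling with the free field \cite{Lup16}, which is specific to that graph and that intensity. By contrast, the limit in Theorem~\ref{T:main} carries no extra randomness.

\medskip
\noindent\textbf{Methods.}
Changing a lattice step by step is an idea used in \cite{Koz07,DKKMO20,CD26}. There the change moves through space, whereas here it moves through scales. Our local replacement arguments are in the spirit of Aizenman and Grimmett \cite{AG91}, and Section~\ref{SS:sub} uses steering as in \cite{GM90}. Lemma~\ref{L:margulis} is a Poisson form of the inequality of Margulis and Talagrand \cite{Mar74,Tal93}; see also \cite{HP}. The welding lemma exploits the fact that chains of loops cross annuli more easily than single loops \cite{CS16,JL26}. A related statement for Brownian segments appears in \cite{Gao26}.

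\medskip
\noindent\textbf{Organisation.}
Section~\ref{S:prelim} collects notation and standard facts. Part~\ref{PartA} studies what a small increase of the intensity can achieve. Part~\ref{PartB} uses this to compare lattices and proves the three theorems.

\section{Preliminaries}\label{S:prelim}

\subsection{Notations}

\begin{itemize}
\item $B(x,r)$ is the closed ball, $B(r)=B(0,r)$, and $K^r$ is the closed $r$-neighbourhood of $K$.
\item A \emph{continuum} is a compact connected set with more than one point. A \emph{configuration} is a countable collection $\omega$ of continua. We set $\omega^r=\{K^r:K\in\omega\}$ and
\[
\omega[r,s;U]=\{K\in\omega:\ r<\diam K\le s,\ K\subset U\}.
\]
Vacuous constraints are omitted, as in $\omega[s;U]$, $\omega[r,s]$, $\omega[s]$ and $\omega[U]$.
\item A \emph{soup} is a Poisson point process of continua. Soups in a union are independent unless stated otherwise, and $\wt\Lc_\delta$ is an independent copy of $\Lc_\delta$.
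\item A \emph{$\beta$-dust} is a soup such that, for every ball $B(x,r)$, the expected number of members with diameter in $(r/2,r]$ that meet it is at most $\beta$. The soup $\Bc(r,\beta)$ gives mass $\beta$ to each ball $B(x,2r)$, $x\in r\Z^3$. It is a $C\beta$-dust.
\item $\Sc^\alpha_\eta(r,s;U)=\{\wp^{\eta\diam\wp}:\wp\in\Lc^\alpha[r,s;U]\}$ is a soup of Brownian \emph{sausages}.
\item We say that $\omega'$ \emph{$w$-follows} $\omega$ if $B(y,w)\lr B(z,w)$ in $\omega'$ whenever the points $y,z$ lie in one cluster of $\omega$.
\end{itemize}

For $\delta>0$, a \emph{$\delta$-set} is a continuum that is a union of edges of $\delta\Z^3$, and $\capa(F)$ is $\delta$ times the discrete capacity of $\delta^{-1}F\cap\Z^3$. The \emph{hull} $\wh K$ of a continuum is $K$ itself if $K$ is a $\delta$-set. Otherwise it is the union of the edges of all closed lattice cubes that meet $K$. Hulls of intersecting sets intersect, and $\wh K$ is within Hausdorff distance $2\delta$ of $K$.

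The case $\delta=0$ is needed only for Theorem~\ref{T:brownian}. There $\capa$ is Newtonian capacity, a $0$-set is a continuum $K$ with $\inf_{x\in K}\capa(K\cap B(x,t))=t^{1+o(1)}$ as $t\to0$, and we take hulls of $0$-sets only. Neighbourhoods of continua and finite connected unions of $0$-sets are $0$-sets. So are Brownian loops, almost surely. Indeed, by L\'evy's modulus of continuity a loop spends time at least $t^{2+o(1)}$ in each ball of radius $t$ centred on it. It spends time at most $r^{2+o(1)}$ in any ball of radius $r$ \cite{DPRZ00}, so its occupation measure in the former ball has potential at most $t^{1+o(1)}$.

\subsection{Setup}\label{SS:setup}

Continua are equipped with the Hausdorff distance. Measures and point processes on continua, labelled or not, carry the vague topology. We use the following known facts.
\begin{itemize}
\item[(P1)] $\mu_0$ is M\"obius invariant \cite[Lemma 4.1]{JL26}.
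\item[(P2)] For $\delta\le r\le R/2$, the loops that meet $B(x,r)$ and leave $B(x,R)$ have $\mu_\delta$-mass at most $Cr/R$ \cite[Section 2]{CS16}, \cite[Section 5.1]{JL26}.
\item[(P3)] $\mu_\delta\to\mu_0$ vaguely as $\delta\to0$. This follows from the local limit theorem and the invariance principle for bridges; see \cite[Theorem 2.2]{SS18} for a quantitative form.
\item[(P4)] For $\alpha>\alpha_c$, $\Lc_1^\alpha$ has almost surely exactly one infinite cluster \cite[Section 3]{CS16}.
\end{itemize}

\noindent\textbf{The standard coupling.}
A \emph{cell} of size $R\in2^\Z$ is the set of continua with diameter in $(R/2,R]$ whose bounding box has its lowest corner in a given cube $R(z+[0,1)^3)$, $z\in\Z^3$. By translation and scale invariance, all cells have the same finite $\mu_0$-mass and their boundaries are $\mu_0$-null. By (P3) there are $e_R\to0$, as $R\to\infty$, such that in each cell of size $R$ the measures $\mu_1$ and $\mu_0$ can be matched within distance $e_RR$, leaving mass at most $e_R$ unmatched. We make this matching whenever $e_R\le1/100$ and leave the other cells unmatched. This gives a measure on pairs, in which one entry may be empty, with marginals $\mu_1$ and $\mu_0$.

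Let $\varphi$ be a M\"obius map; loops through its pole are discarded. By (P1), pushing this measure forward couples $\varphi(\Lc_1)$ with $\Lc$, matched loops having equal labels. When several maps are involved, we take the lattice soups conditionally independent given $\Lc$. Any two of them are then the marginals of one Poisson process of pairs. We record a consequence.
\begin{itemize}
\item[(P5)] Fix $\alpha>0$ and $\beta,\eta\in(0,1)$. Let $\sigma$ be a similarity of ratio $\delta$, with $\delta/r$ small enough. Thicken each loop of $\sigma(\Lc_1^\alpha)[r,s;U]$ by $\eta/3$ times its diameter. The resulting sets can be covered, member by member, by the union of $\Sc_\eta^\alpha(r,s;U^s)$ and an independent $\beta$-dust with diameters in $(r,2s]$.
\end{itemize}
The dust consists of the thickened loops that are unmatched, or whose Brownian match has diameter outside $(r,s]$.

\subsection{Classical lemmas}

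We use the FKG inequality, the square-root trick and Russo's formula for Poisson processes \cite{LP18}, as well as the comparison of finitely dependent fields with product measures \cite{LSS97}.

\begin{lemma}\label{L:hit}
There are $a_0,c>0$ and $C_1\ge20$ such that the following holds. Call $F$ \emph{$t$-fat} if $\capa(F)\ge a_0t$. For $\delta\ge0$, $t>0$ with $t\ge C_1\delta$, and compact sets $F,F'\subset B(x,t)$,
\[
\mu_\delta\big(\wp\subset B(x,3t),\ \diam\wp\ge t,\ \wp\text{ is $t$-fat and meets $F$ and $F'$}\big)\ge c\,\capa(F)\capa(F')/t^2.
\]
\end{lemma}

\begin{proof}
Take $\delta=1$; the Brownian case is the same. Let a walk start in $B(x,t)$. Call a block of $\lfloor t^2\rfloor$ steps confined if it stays in $B(x,3t)$ and ends in $B(x,t)$.

Sum the equilibrium measure of $F$ along the middle third of a block, killing the walk when it leaves $B(x,3t)$. This sum has mean at least $c\capa(F)/t$. By the Markov property, its mean given that it is positive is at most $1$. So a block is confined and hits $F$ with probability at least $c\capa(F)/t$. The occupation measure of a block has expected Green energy at most $Ct^3$. So, for $a_0$ small, a block is confined, $t$-fat and of diameter at least $t$ with probability at least $c$.

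Use three blocks for these three requirements. For even $n\in[4t^2,5t^2]$, the walk then returns to its root at time $n$, without leaving $B(x,3t)$, with probability at least $ct^{-3}$. Sum over roots and over $n$ in \eqref{E:measures}.
\end{proof}

We take $a_0$ so small that a vertex of $\delta\Z^3$ is $C_1\delta$-fat and that a ball of radius $t\ge C_1\delta$ is $t$-fat.

\begin{lemma}\label{L:margulis}
Let $X$ be a Poisson process with finite intensity $\nu$ and let $f$ take values in $\{0,1\}$. Set $D_\wp f=f(X\cup\{\wp\})-f(X)$ and $M=\int(D_\wp f)^2\nu(\d\wp)$. Then
\[
\operatorname{Var}f\le\E\sqrt M\le\big(\E[M]\,\P(M>0)\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $P_t$ be the operator that keeps each point with probability $t$ and adds a fresh Poisson process of intensity $(1-t)\nu$. The covariance identity \cite[Chapter 20]{LP18} reads
\[
\operatorname{Var}f=\int_0^1\E\int D_\wp f\;P_tD_\wp f\;\nu(\d\wp)\,\d t.
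\]
Given the kept points, the first chaos of $f$ in the fresh process has variance at most $1/4$. With Jensen's inequality this gives $\int(P_tD_\wp f)^2\nu(\d\wp)\le1/(4(1-t))$. Conclude by Cauchy--Schwarz.
\end{proof}

\part{Sprinkling}\label{PartA}

\section{Welding, dust and sausages}

In this section $\delta\ge0$, and no constant depends on $\delta$.

\subsection{Welding lemma}

A lattice path can be so thin that a loop of comparable size is unlikely to hit it. Chains of loops of increasing sizes remove this difficulty.

\begin{lemma}\label{L:weld}
For every $\eps>0$ there is $c_\eps>0$, and for every $\beta>0$ there is $M=M(\eps,\beta)$, such that the following holds. Let $K_1,K_2$ be $\delta$-sets of diameter at least $R\ge30C_1\delta$, and let $x_k\in K_k\cap B(x,R)$. Each of the following soups connects $K_1$ to $K_2$ with probability at least $c_\eps$:
\begin{itemize}
\item[(a)] the loops of $\Lc^\eps_\delta$ that lie in some $B(x_k,R/10)$, together with those that lie in $B(x,6R)$ and have diameter at least $2R$;
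\item[(b)] the members of $\Lc^\eps_\delta[r,\infty]\cup\wh{\Bc(r,\beta)}$ that lie in $B(x,6R)$, for any $r>0$ with $C_1\delta\le r\le R/M$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the members of $\Lc_\delta^\eps$ in case (a), and of $\Lc^\eps_\delta[r,\infty]\cup\wh{\Bc(r,\beta)}$ in case (b). Fix $K\in\{K_1,K_2\}$. Say that $K$ is \emph{$t$-grown at $y\in K$} if the cluster of $K$, formed with members lying in $B(y,3t)$, contains a $t$-fat subset of $B(y,3t)$. Let $p(t)$ be the infimum over $y$ of the probability of this event. We claim that there are $m$ and $p_0>0$, depending only on $\eps$, such that
\begin{equation}\label{E:growth}
p(t')\ge\min(2p(t),p_0),\qquad t'=30^mt\le R,
\end{equation}
provided $t\ge C_1\delta$, and $t\ge r$ in case (b).

The set $K$ contains points $y_i$ at distance $7ti$ from $y$, for $0\le i\le t'/(14t)$. The balls $B(y_i,3t)$ are disjoint. So $K$ is $t$-grown at some $y_i$ with probability at least $\frac12\min(30^mp(t)/14,1)$. Let $F$ be a fat set that witnesses this.

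For $1\le j<m$, say that trial $j$ succeeds if $F$ is hit by a loop as in Lemma~\ref{L:hit}, with centre $y_i$ and scale $30^jt$. The trials use disjoint ranges of diameters, none of which has been examined yet. After discarding some successes at random, trial $j$ succeeds with probability exactly $c_130^{-j}$, where $c_1=c_1(\eps)\le1/2$. It is then the last success with probability at least $c_130^{-j}/2$. In that case we have a $30^jt$-fat loop inside $B(y,t')$. With probability at least $c_130^{j-m}$, this loop is hit by a loop as in Lemma~\ref{L:hit} with centre $y$ and scale $t'$. Summing over $j$,
\[
p(t')\ge\tfrac14\min\big(30^mp(t)/14,1\big)\,(m-1)\,c_1^2\,30^{-m},
\]
which gives \eqref{E:growth} for $m$ large.

In case (b), $p(r)\ge1-e^{-\beta}$, by considering the ball centred nearest to $y$. In case (a) with $\delta>0$, $p(C_1\delta)=1$. In case (a) with $\delta=0$, Lemma~\ref{L:hit} gives $p(t)\ge t^{o(1)}$ as $t\to0$. In all cases, iterating \eqref{E:growth} gives a scale $t\in(30^{-m-1}R,R/30]$ at which $p(t)\ge p_0$ for both sets. By FKG, each $K_k$ is $t$-grown at $x_k$, simultaneously, with probability at least $p_0^2$. Lemma~\ref{L:hit}, with centre $x$ and scale $2R$, then joins the two fat sets with probability bounded below in terms of $\eps$.
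\end{proof}

\begin{corollary}\label{C:touch}
For all $\eps,d,\gamma>0$ and $N\ge2$ there is $\zeta>0$ such that the following holds for $\delta\le\zeta$.
\begin{itemize}
\item[(a)] Two $\delta$-sets of diameter at least $d$ that meet $B(x,\zeta)$ are connected in $\Lc_\delta^\eps[B(x,d)]$ with probability at least $1-\gamma$.
\item[(b)] Let $\omega$ be a configuration of $\delta$-sets, and let $K_1,\dots,K_N$ be $\delta$-sets of diameter at least $d$. Suppose that $K_1^\zeta\lr K_2^\zeta$ in $\omega\cup\{K_i^\zeta\}$. Then $K_1\lr K_2$ in $\omega\cup\{K_i\}\cup\Lc_\delta^\eps[d]$ with probability at least $1-\gamma$. One only needs new loops that lie within distance $d$ of two distinct members of $\omega\cup\{K_i\}$.
\end{itemize}
\end{corollary}

\begin{proof}
(a) Apply Lemma~\ref{L:weld}(a) with $R=30^jC_1\zeta\le d/6$, $j\ge1$, and with $x_k\in\partial B(x,R)$. Different values of $j$ use disjoint sets of loops, and the number of values tends to infinity as $\zeta\to0$.

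(b) Let $\zeta_1\le d/4$ be given by (a) for $(\eps,d/4,\gamma/2N)$. Take a shortest connecting chain. Two consecutive sets $K_i^\zeta,K_j^\zeta$ in it either intersect, or are both met by a finite connected union $K$ of members of $\omega$. If they intersect or if $\diam K\le\zeta_1/2$, then $K_i$ and $K_j$ are within distance $\zeta_1$, and (a) joins them. Otherwise, for $\zeta$ small, (a) with $\zeta_1/2$ in place of $d$ joins $K$ to both. There are at most $2N$ such joins.
\end{proof}

\subsection{Absorbing dust and sausages}

\begin{lemma}[Dust]\label{L:dust}
For every $\eps>0$ there are $\beta,C>0$ such that the following holds. Let $U$ be bounded, $0<r<s$ and $\delta\le r/C$. Let $\Dc$ be a $\beta$-dust whose members lie in $U$ and have diameters in $(r,s]$. For every configuration $\omega$ and all continua $A,B$ of diameter at least $Cs$,
\[
\P(A\lr B\inn\omega\cup\Dc)\le\P\big(\wh A\lr\wh B\inn\wh\omega\cup\Lc_\delta^\eps[Cs;U^{Cs}]\big).
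\]
\end{lemma}

\begin{proof}
Set $N=3\cdot37^3$, $\eps'=\eps/N$, $b=c_{\eps'}$ and $M=\max(36,M(\eps',b/2N))$. Let $R_j=M^jr$, and let $J$ be minimal with $R_J\ge s$. A member of $\Dc$ with diameter in $(R_{j-1},R_j]$ meets some $B(x,R_j)$ with $x\in R_j\Z^3$, and so lies in $B(x,2R_j)$. If $\beta$ is a small multiple of $bM^{-3}$, we can thus cover $\Dc$ by the balls near $U$ of independent soups $\Bc(R_j,b/2)$, $1\le j\le J$. Replace all sets by their hulls.

We now eliminate the balls one site at a time, for $j=J,J-1,\dots,0$. When level $j$ is treated, each of its balls has mass at most $b$. If $j\ge1$, we replace the ball at $x$ by a fresh copy of the soup in Lemma~\ref{L:weld}(b), with parameters $\eps'$, $b/2N$, $R=3R_j$ and $r=R_{j-1}$. In total this adds mass at most $b/2$ to each ball of level $j-1$, as required. If $j=0$, we replace the ball by a fresh copy of $\Lc^{\eps'}_\delta[B(x,18R_0)]$.

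No replacement decreases the connection probability. To see this, condition on everything else. We may assume that $\wh A$ and $\wh B$ are connected with the ball and not without it. Then each of their clusters contains a $\delta$-set of diameter at least $3R_j$ that meets $B(x,3R_j)$. The replacement joins these sets with probability at least $b$, while the ball was present with probability at most $b$.

A given loop can be used at no more than three levels, and at no more than $37^3$ sites per level. So the total intensity used is at most $\eps$. All loops used have diameter at most $Cs$ and lie in $U^{Cs}$.
\end{proof}

\begin{lemma}[Sausages]\label{L:sausage}
For all $\alpha,\beta>0$ there is $\eta\in(0,1/10)$ such that the following holds when $\delta/r$ is small enough. For bounded $U$ and $s>r$ there is a $\beta$-dust $\Dc$, with members in $U^{10s}$ and diameters in $(\eta r,10s]$, such that for every $\omega$ and all continua $A,B$ of diameter at least $s$,
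\[
\P\big(A\lr B\inn\omega\cup\Sc^\alpha_\eta(r,s;U)\big)\le\P\big(A\lr B\inn\omega\cup\Lc^\alpha_\delta[r,s;U^s]\cup\Dc\big).
\]
\end{lemma}

\begin{proof}
\emph{A Wiener-type estimate.} Fix $N$, a cell of size $R$, and a connected set $K$ of diameter at least $R/2$. Say that $\wp$ \emph{grazes} $K$ if $\wp\cap K^{\eta R}$ is nonempty but does not contain $N$ points at mutual distances at least $20\eta R$. We claim that the $\mu_0$-mass of grazing loops in the cell tends to $0$ with $\eta$, uniformly in $K$.

Take $R=1$ and start a Brownian motion at $y\in K^\eta$. Let $j\ge2$ with $4\cdot10^j\eta\le\sqrt\eta$. The set $K$ crosses the shell with radii $10^j\eta$ and $2\cdot10^j\eta$ around $y$. Placing equal masses on $\eta$-balls centred on $K$, at equally spaced distances from $y$, shows that the part of $K^\eta$ in this shell has capacity at least $c10^j\eta/j$. Between its first visits to the radii $10^j\eta/2$ and $4\cdot10^j\eta$, the motion therefore hits that part with conditional probability at least $c/j$. Since $\sum1/j=\infty$, it does so in $N$ different shells with probability tending to $1$, within a time tending to $0$.

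To pass to loops, discard a small mass so that the duration $t$ lies in a compact subset of $(0,\infty)$. By time reversal we may assume that the loop meets $K^\eta$ before time $t/2$. On $[0,3t/4]$ the bridge has a bounded density with respect to Brownian motion. The claim follows.

\emph{Replacement.} Use the standard coupling, or the identity if $\delta=0$. Put into the dust the sausage of every Brownian loop that has no match in $\Lc_\delta^\alpha[r,s]$ within distance $\eta R$, where $R$ is the size of its cell. This contribution is small when $\delta/r$ is small. In each cell, split the remaining pairs into $n$ independent Poisson pieces of equal intensity. Each has mass $m\le m_0/n\le1/2$, where $m_0=m_0(\alpha)$.

We treat the pieces one at a time. Let $B_*$ be a ball of radius $2R$ containing all sausages of the cell, and let $\beta'$ be a small multiple of $\min(\beta,1)$. Replace the sausages of the piece by three independent families:
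\begin{itemize}
\item the loops matched with them;
\item the balls of a copy of $\Bc(10\eta R,\beta'/n)$ that meet $B_*$;
\item the ball $B_*$, with mass $\beta'/n$.
\end{itemize}
All added balls, together with the discarded sausages, form a $\beta$-dust.

Condition on everything else, and let $K_1,K_2$ be the clusters of $A$ and $B$. We may assume that they are distinct and both meet $B_*$. Let $q_0\le m$ be the connection probability before the replacement, and let $q$ be the one given by the first two families.

Suppose the piece contains exactly one loop $\wp$, whose sausage meets $K_1$ and $K_2$, and suppose $\wp$ grazes neither. For each $k$ we have $N$ separated points of $\wp$ within $\eta R$ of $K_k$. The small balls centred nearest to these points are distinct, and each of them meets both $K_k$ and the match of $\wp$. Hence
\[
q_0\le q+m^2+2m\,e^{-N\beta'/n}+o_\eta(1)/n.
\]
Choose $n$, then $N$, then $\eta$, so that $q_0\le q+\beta'/(4n)$. If $q\ge1/2$, then $q\ge q_0$. Otherwise $B_*$ raises the connection probability by $(1-q)(1-e^{-\beta'/n})\ge\beta'/(4n)$. In both cases the replacement does not decrease it.
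\end{proof}

The next statement follows by applying Lemma~\ref{L:sausage}, and then Lemma~\ref{L:dust} with $\omega,A,B$ thickened by $\zeta/2$. Its constants also work for all smaller values of $\alpha$.

\begin{proposition}\label{P:absorb}
For all $\alpha,\eps>0$ there are $\beta_0,\eta_0,C>0$ such that the following holds when $\delta/r$ is small enough. Let $U$ be bounded and $s>r$. Let $Y$ be the union of $\Lc_\delta^\alpha[r;U]$, of $\Sc^\alpha_{\eta_0}(r,s;U)$ and of a $\beta_0$-dust in $U$ with diameters in $(r,2s]$. For every $\omega$, all continua $A,B$ of diameter at least $Cs$ and every $\zeta>4\delta$, the probability that $A\lr B$ in $\omega\cup Y$ is at most
\begin{equation}\label{E:Theta}
\Theta_\delta:=\P\big(A^\zeta\lr B^\zeta\inn\omega^\zeta\cup\Lc^\alpha_\delta[s;U^{Cs}]\cup\wt\Lc^\eps_\delta[Cs;U^{Cs}]\big).
\end{equation}
\end{proposition}

\section{The influence of small loops}

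\subsection{Large loops decide at most intensities}

Fix continua $A,B$ (balls if $\delta=0$) and $s>0$. For $\alpha,u>0$, $0<\kappa'\le\kappa<s$ and $\zeta\ge2\delta$, set
\begin{align*}
E&=\big\{\wh A\lr\wh B\inn\Lc^\alpha_\delta[s;B(u)]\big\},\\
E^+&=\big\{A^\zeta\lr B^\zeta\inn\Lc_\delta^\alpha[\kappa';B(u)]\cup\Lc_\delta^\alpha[\kappa',s;B(u)]^\zeta\big\}\supset E,\\
p&=\P\big(E\mid\Lc^\alpha_\delta[\kappa,\infty]\big),\qquad
\Delta_\delta(\alpha,u)=\E[p(1-p)]+\P(E^+\setminus E).
\end{align*}

\begin{lemma}\label{L:decide}
Let $I,J\subset(0,\infty)$ be compact intervals and let $\gamma>0$. For all small enough $\kappa$ and every $\kappa'\in(0,\kappa]$, there is $\zeta>0$ such that for all $\delta\in[0,\zeta/2]$,
\[
\int_I\int_J\Delta_\delta(\alpha,u)\,\d u\,\d\alpha\le\gamma.
\]
\end{lemma}

\begin{proof}
We may assume that $A$ and $B$ are disjoint. The function $\Phi(\alpha,u)=\P(E)$ is nondecreasing in both variables and takes values in $[0,1]$. For $\eps>0$, the increment $\Psi(\alpha,u)=\Phi(\alpha+\eps,u+\eps)-\Phi(\alpha,u)$ therefore has integral at most $\eps(|I|+|J|)$ over $I\times J$.

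Let $\delta>0$. Apply Lemma~\ref{L:margulis} to the loops of diameter at most $\kappa$, conditionally on the others. By Russo's formula, $\E[M]\le\alpha\,\partial_\alpha\Phi$, whose integral is at most $|J|\max I$. If $M>0$, then $E$ fails and the clusters of $\wh A$ and $\wh B$ both meet a ball of radius $\kappa$ centred in $B(u)$. For $\kappa$ small and $\delta\le\kappa$, Corollary~\ref{C:touch}(a) shows that the loops with labels in $(\alpha,\alpha+\eps]$ then produce the event $E$ with parameters $(\alpha+\eps,u+\eps)$, with conditional probability at least $1/2$. So $\P(M>0)\le2\Psi$, and by Cauchy--Schwarz,
\[
\int_I\int_J\E[p(1-p)]\le\big(|J|\max I\big)^{1/2}\big(2\eps(|I|+|J|)\big)^{1/2}.
\]
For $\delta=0$, the left side tends to $0$ with $\kappa$ by martingale convergence.

By (P2) there is $N$ such that $\Lc_\delta^\alpha[\kappa',s;B(u)]$ has more than $N$ loops with probability at most $\eps$. Apply Corollary~\ref{C:touch}(b) to these loops and to $\wh A,\wh B$. For $\zeta$ small it gives, in the same way, $\P(E^+\setminus E)\le\eps+2\Psi$. It remains to choose $\eps$ small at the outset.
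\end{proof}

We use $\Delta_\delta$ to turn inequalities between probabilities into approximate inclusions of events. Let $F$ be an event, let $\Gc$ be a $\sigma$-field, and let $\Gc'$ be a $\sigma$-field containing $\sigma(\Lc_\delta^\alpha[\kappa,\infty])$. If $\Delta_\delta(\alpha,u)\le\gamma^2$, then
\begin{equation}\label{E:upgrade}
\P(F\setminus E)\le3\gamma+\P\big(\P(F\mid\Gc)>\P(E^+\mid\Gc')+\gamma\big).
\end{equation}
Indeed, $F\cap\{\P(F\mid\Gc)\le2\gamma\}$ has probability at most $2\gamma$. Expected conditional variances decrease under refinement, so $\E[\P(E^+\mid\Gc')\mathbf 1_{E^c}]\le\Delta_\delta(\alpha,u)$. Hence $E^c\cap\{\P(E^+\mid\Gc')>\gamma\}$ has probability at most $\gamma$.

\subsection{Subcritical estimates}\label{SS:sub}

\begin{proposition}\label{P:sub}
Let $\alpha<\alpha_c$ and $\rho,R>0$. Then
\begin{itemize}
\item[(a)] $\displaystyle\lim_{\kappa\to0}\limsup_{\delta\to0}\P\big(\Lc_\delta^\alpha[\kappa]\text{ has a cluster of diameter $>\rho$ that meets }B(R)\big)=0$;
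\item[(b)] $\displaystyle\lim_{r\to0}\limsup_{\delta\to0}\P\big(B(r)\lr\partial B(1)\inn\Lc_\delta^\alpha\big)=0$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $Q=[-1,1]^3$, and let $H_\delta(r)$ be the event that the union of the loops of $\Lc_\delta^\alpha[1]$ contains a path from $rQ$ to $\partial Q$. We first show that
\begin{equation}\label{E:nocross}
\limsup_{\delta\to0}\P(H_\delta(r))<1\qquad\text{for some }r>0.
\end{equation}
Suppose not. Fix $\eps$ with $\alpha+\eps<\alpha_c$, and $\beta$ such that Lemma~\ref{L:dust} applies to $\Bc=\Bc(r,\beta)$. Divide $\partial Q$ into its $24$ quarter-faces. By the square-root trick, along a sequence $\delta\to0$, each of them is reached from $rQ$ by a path inside $Q$ with probability tending to $1$. Such a path meets at least $c/r$ of the balls $B(x,2r)$, $x\in r\Z^3$, centred within $1/20$ of its endpoint.

Call $z\in\Z^3$ \emph{good} if two conditions hold. First, some ball of $\Bc$ is centred in $20z+(-10,10)^3$. Second, for every $x\in r\Z^3\cap B(20z,100)$ and every quarter-face, a path of loop edges inside $x+2Q$ joins $B(x,2r)$ to a ball $B(x',2r)\in\Bc$, with $x'-x$ within $1/10$ of that quarter-face. Goodness has a bounded range of dependence. Its probability is at least $1-Cr^{-3}e^{-c\beta/r}-o(1)$ along the sequence. So, for suitable $r$ and $\delta$, there is an infinite path of good sites from $0$ with probability at least $1/2$.

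Let $z$ be good, let $z'$ be a neighbour, and start from a ball centred at $x\in20z+(-10,10)^3$. As long as $y=x-20z'$ satisfies $\|y\|_\infty\ge10$, choose a quarter-face on which $\langle v,y\rangle\le-\|y\|_\infty$ and move to the corresponding $x'$. This changes $|y|^2$ by at most $-2\|y\|_\infty+|y|/5+4\le-1$. We therefore stay in $B(20z,100)$ and reach $20z'+(-10,10)^3$. Consequently $B(20)\lr\partial B(R')$ in $\Lc_\delta^\alpha\cup\Bc$ with probability at least $1/2$, for every large $R'$. By Lemma~\ref{L:dust}, $\Lc^{\alpha+\eps}_\delta$ has an infinite cluster with positive probability. This contradiction proves \eqref{E:nocross}.

(a) Take $\alpha'\in(\alpha,\alpha_c)$, and $r$ as in \eqref{E:nocross} for $\alpha'$. Apply Lemma~\ref{L:decide} with $A=rQ/2$, $B=\partial(2Q)$, $s=1$, $I=[\alpha,\alpha']$ and $J=[10,11]$. On $I\times J$ we have $\E[1-p]\ge c$, and
\[
p\ge\P\big(\wh A\lr\wh B\inn\Lc_\delta^\alpha[\kappa]\big)\qquad\text{almost surely.}
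\]
The right side is therefore at most $\gamma/(c|I|)$ for small $\kappa$ and $\delta$. A cluster as in (a) makes this crossing in one of finitely many rescaled and translated copies of $(A,B)$.

(b) By (P2), with probability bounded below no loop of diameter larger than $1$ meets $Q$. So \eqref{E:nocross} remains true when all loops are allowed, say with bound $1-c$. Consider the shells $\theta^i(Q\setminus rQ)$ for $1\le i\le k$. By (P2), the probability that some loop meets two of them tends to $0$ with $\theta$. Crossings by loops that meet only one shell are independent. The limit in (b) is thus at most $(1-c)^k$ for every $k$.
\end{proof}

\subsection{From domination to inclusion}

\begin{definition}\label{D:dom}
A sequence of soups $(Y_n)$ is \emph{$\alpha$-dominated} in a bounded set $U$ if for every $\eps>0$ there is $C\ge1$ such that, for all $s,\zeta>0$, all finite $\omega$ and all continua $A,B$ of diameter at least $Cs$,
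\begin{equation}\label{E:dom}
\limsup_{n\to\infty}\P(A\lr B\inn\omega\cup Y_n[s;U])\le\liminf_{\delta\downarrow0}\Theta_\delta,
\end{equation}
with $\Theta_\delta$ as in \eqref{E:Theta}. It is \emph{Brownian $\alpha$-dominated} if this holds with $\Theta_0$ on the right.
\end{definition}

\begin{proposition}\label{P:follow}
Let $(Y_n)$ be $\alpha$-dominated in $U\subset B(R)$, and let $\delta_n\to0$ be positive. Consider couplings in which $Y_n\to\Lc^\alpha$ and $\Lc_{\delta_n}\to\Lc$ in probability. Then for all $\alpha'>\alpha$ and $s,w>0$,
\[
\P\big(\Lc^{\alpha'}_{\delta_n}[s;B(R+2)]\ \text{$w$-follows}\ Y_n[s;U]\big)\longrightarrow1.
\]
The same holds with $\delta_n=0$ if $(Y_n)$ is Brownian $\alpha$-dominated.
\end{proposition}

\begin{proof}
Cover $U$ by finitely many balls of radius $w/4$. Let $A,B$ be two of them, and let $F=\{A\lr B\inn Y_n[s;U]\}$. It suffices to show that, outside an event of small probability, $F$ implies $\wh A\lr\wh B$ in $\Lc^{\alpha'}_{\delta_n}[s;B(R+2)]$.

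Let $\eps=(\alpha'-\alpha)/2$, and let $C$ be as in Definition~\ref{D:dom}. Fix $\gamma>0$. Apply Lemma~\ref{L:decide} with $I=[\alpha+\eps,\alpha']$, $J=[R+1,R+2]$, $\kappa<\min(1,s,w/2)$ and $\kappa'=\kappa/C$. For large $n$ we can choose $(\alpha_n,u_n)\in I\times J$ with $\Delta_{\delta_n}(\alpha_n,u_n)\le\gamma^2$. We use \eqref{E:upgrade} with
\[
\Gc=\sigma\big(Y_n[\kappa',s;U]\big),\qquad\Gc'=\sigma\big(\Lc^{\alpha_n}_{\delta_n}[\kappa,\infty],\ \Lc^\alpha_{\delta_n}[\kappa',\kappa]\big).
\]
Let $\omega=\Lc^\alpha[\kappa',s;B(R+\frac12)]$. With probability tending to $1$, every member of $Y_n[\kappa',s;U]$ is within distance $\zeta/3$ of a loop of $\omega$, and every loop of $\omega$ is within $\zeta/3$ of a loop of $\Lc^\alpha_{\delta_n}[\kappa',s;B(R+1)]$. On this event
\[
\P(F\mid\Gc)\le f_n(\omega)\qquad\text{and}\qquad\P(E^+\mid\Gc')\ge g_n(\omega),
\]
where $f_n$ and $g_n$ are the probabilities on the two sides of \eqref{E:dom}, for the configuration $\omega^{\zeta/3}$, cutoff $\kappa'$, thickening $\zeta/3$ and mesh $\delta_n$. For the second bound, note that $\Gc'$ is independent of $\Lc_{\delta_n}^\alpha[\kappa']$ and of the loops with label in $(\alpha,\alpha+\eps]$ and diameter at most $C\kappa'=\kappa$.

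By \eqref{E:dom}, $\limsup_n(f_n(\omega)-g_n(\omega))\le0$ for every $\omega$. So the last term of \eqref{E:upgrade} tends to $0$, and $\limsup_n\P(F\setminus E)\le3\gamma$.
\end{proof}

\part{The scaling limit}\label{PartB}

\section{Changing the lattice}

The goal of this section is to show that M\"obius images of fine lattice soups are dominated in the sense of Definition~\ref{D:dom}.

\subsection{Exchanging the small loops}

\begin{lemma}\label{L:exchange}
For every $\beta\in(0,1)$ there is $p>0$ with the following property. Let $\eta,q\in(0,1)$, let $L\ge10$ be an integer, and set $\Lambda=4L/\eta$. Then there is $\gamma>0$ such that the following holds.

Let $U$ be bounded. Let $W,W'$ be soups with diameters at most $1$ and finitely many members in $U^{5L}$. Suppose they are the marginals of a Poisson process of pairs, in which paired members are at distance at most $1$. Let $\Pi$ be an independent soup with diameters in $(1,\Lambda]$. Assume that for all $x\in\Z^3\cap U^L$,
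\begin{itemize}
\item[(i)] $\P(W\text{ has a cluster of diameter $>L$ that meets }B(x,L))\le p$;
\item[(ii)] $\P(W'[B(x,3L)]\text{ does not $\frac\eta2$-follow }W[B(x,2L)])\le\gamma$;
\item[(iii)] $\P(\text{no member of $\Pi$ meets }B(x,11L))\ge q$.
\end{itemize}
Then there is a $\beta$-dust $\Dc$, with members in $U^{7\Lambda}$ and diameters in $[4L,12\Lambda]$, such that for all $\omega,A,B$,
\[
\P(A\lr B\inn\omega\cup\Pi\cup W[U])\le\P\big(A^L\lr B^L\inn\omega^L\cup\Pi^{\eta/2}\cup W'[U^{4L}]\cup\Dc\big).
\]
\end{lemma}

\begin{proof}
We modify the model in two steps, neither of which decreases the connection probability.

\emph{Step 1: long clusters.} Call a cluster of $W[U]$ long if its diameter exceeds $L$, and short otherwise. Mark $x\in L\Z^3$ if a long cluster meets $B(x,L)$. For $x\in\Z^3\cap U^1$, put an \emph{old $x$-link} between two members of $\Pi$ if one cluster of $W[B(x,2L)]$ meets both. Links are additional edges in the intersection graph.

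Each long cluster is covered by a connected family of marked balls $B(x,L)$. A short cluster that joins two members of $\Pi$ gives an old link. Any other two sets joined by a short cluster are within distance $L$. We may therefore delete $W$, provided we keep the links given by short clusters, thicken $\omega,A,B$ by $L$, and add $B(x,2L)$ at each marked site.

Given the long clusters, the rest of $W[U]$ is a Poisson process on the continua that avoid them, conditioned on the decreasing event that it has no long cluster. Links are increasing in $W$. By FKG we may thus use all the old links of an independent copy of $W$, which we again call $W$. The event in (i) depends only on the members that meet $B(x,2L)$. So by \cite{LSS97}, for $p$ small, the balls at marked sites are dominated by an independent $\beta/2$-dust.

\emph{Step 2: links.} Let $W'$ be coupled with this copy of $W$, and replace $\Pi$ by $\Pi^{\eta/2}$. For $x\in\Z^3\cap U^1$, add a \emph{new $x$-link} between two members of $\Pi^{\eta/2}$ if one cluster of $W'[B(x,3L)]$ meets both. Outside the event in (ii), the two ends of each old $x$-link intersect or are joined by a new link.

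Let $b$ be a small multiple of $\beta\Lambda^{-3}$, and let $\gamma=(1-e^{-b})q$. For each $x$ in turn, we delete the old $x$-links and add the ball $B(x,6\Lambda)$, independently, with mass $b$. The added balls form a $\beta/2$-dust.

To check one such operation, let $Z_x$ be the set of pairs with a member inside $B(x,3L)$. Let $\Pi_x$ be the set of members of $\Pi$ that meet $B(x,11L)$. Condition on everything except $Z_x$ and $\Pi_x$. The members of $Z_x$ lie in $B(x,4L)$, so any link that depends on $Z_x$ has both ends in $\Pi_x$. Hence the configuration $\xi$ obtained by setting $\Pi_x=\varnothing$ is determined. There are three cases.
\begin{itemize}
\item If $\xi$ connects $A^L$ to $B^L$, the connection holds surely, before and after the operation.
\item If $\xi\cup\{B(x,6\Lambda)\}$ does not connect them, the connection fails surely. Indeed, this ball contains $\Pi_x^{\eta/2}$ and meets every set linked to it.
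\item Otherwise, let $q'$ be the probability that the connection fails with neither the old $x$-links nor the ball. By (iii), $q'\ge q$. The event in (ii) depends only on $Z_x$, so before the operation the failure probability was at least $q'-\gamma$. After it, the failure probability is $e^{-b}q'\le q'-\gamma$.
\end{itemize}
At the end only new links remain, and they are realised by $W'[U^{4L}]$.
\end{proof}

\subsection{Two meshes that make the same connections}

\begin{lemma}\label{L:recur}
Let $I\subset(0,\infty)$ be a compact interval of positive length, let $L\ge10$, and let $\eta,\gamma\in(0,1)$. There are $\alpha_*\in I$, a neighbourhood $\Nc$ of the identity in the group $(0,\infty)\times SO(3)$ of linear similarities, and a set $\mathsf M$ of meshes accumulating at $0$, with the following property. For all $a,b\in\mathsf M$ and $\sigma\in\Nc$, the soups $W=\Lc_a^{\alpha_*}[1]$ and $W'=\sigma(\Lc_b^{\alpha_*})[1]$, in the standard coupling, satisfy Lemma~\ref{L:exchange}(ii) at every $x$.
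\end{lemma}

It is essential that $W$ and $W'$ have the same intensity, because the lemma will be used an unbounded number of times.

\begin{proof}
Cover $B(2L+1)$ by finitely many balls of radius $\eta/8$. Let $k$ be the number of pairs $(A,B)$ of these balls, and let $\gamma_1=\gamma/(4k)$. Apply Lemma~\ref{L:decide} to all pairs, with $s=1$, $J=[2L+2,2L+3]$ and common values of $\kappa'=\kappa$ and $\zeta$. We can arrange that, for each small $\delta$, at least half of the points of $I\times J$ satisfy $\Delta_\delta\le\gamma_1^2$ for every pair. By Fatou's lemma, some point $(\alpha_*,u)$ does so for infinitely many $\delta\in\{2^{-1},2^{-2},\dots\}$.

There are finitely many configurations $\xi$ whose members are unions of closed cubes of the grid $\frac\zeta4\Z^3$ inside $B(u+1)$. By compactness we can pass to an infinite set $\mathsf M$ of these meshes on which each of the finitely many quantities
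\[
h_\delta(\xi)=\P\big(A^\zeta\lr B^\zeta\inn\xi\cup\Lc_\delta^{\alpha_*}[\kappa;B(u)]\big)
\]
varies by at most $\gamma_1$.

Fix $x$. Let $\tau$ be the translation by the point of $a\Z^3$ nearest to $x$. Let $\tau'$ be $\sigma$ followed by the translation by the point of $\sigma(b\Z^3)$ nearest to $x$. Then $X=\tau^{-1}\Lc_a^{\alpha_*}$ and $X'=(\tau')^{-1}\sigma(\Lc_b^{\alpha_*})$ have the laws of $\Lc_a^{\alpha_*}$ and $\Lc_b^{\alpha_*}$. Both soups are coupled with the same Brownian soup. So, with probability tending to $1$ as $(a,b,\sigma)\to(0,0,\mathrm{id})$, uniformly in $x$, two things hold. Every loop of $X[\kappa,1;B(u)]$ is within $\zeta/2$ of a loop of $X'[\kappa,1;B(u)]$, and $\tau'$ maps $X'[1;B(u)]$ into $W'[B(x,3L)]$.

On this event, form $\xi$ by replacing each loop of $X[\kappa,1;B(u)]$ by the union of the grid cubes that it meets. Writing $E(X)$ for the event $E$ applied to $X$, we get
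\[
\P\big(E(X)\mid X[\kappa,\infty]\big)\le h_a(\xi)\le h_b(\xi)+\gamma_1\le\P\big(E^+(X')\mid X'[\kappa,\infty]\big)+\gamma_1.
\]
By \eqref{E:upgrade}, $\P(E(X)\setminus E(X'))\le3\gamma_1+o(1)$. If $y\in\tau A$, then $\tau'\wh A\subset B(y,\eta/2)$ once $(a,b,\sigma)$ is close to $(0,0,\mathrm{id})$. Summing over the $k$ pairs, the probability in (ii) is at most $3\gamma/4+o(1)$. It remains to take $\Nc$ small and to remove finitely many meshes from $\mathsf M$.
\end{proof}

\subsection{Rotations and dilations}

\begin{proposition}\label{P:similar}
Let $\alpha<\alpha_c$, and let $\sigma_n$ be similarities whose ratios tend to $0$. Then $(\sigma_n(\Lc_1^\alpha))$ is $\alpha$-dominated in every bounded set $U$, with a constant $C$ that depends only on $\alpha$ and $\eps$.
\end{proposition}

\begin{proof}
\emph{Constants.} Fix $\eps$ with $\alpha+\eps<\alpha_c$. We prove \eqref{E:dom} with $2\eps$ in place of $\eps$. Let $\beta_0,\eta_0$ be given by Proposition~\ref{P:absorb} for $(\alpha+\eps,\eps)$. We apply Lemma~\ref{L:exchange} with $\eta=\eta_0/3$ and with $\beta$ a small multiple of $\beta_0$. By Proposition~\ref{P:sub}(a) and scaling, we can choose $L$ so that (i) holds for $\Lc_a^{\alpha+\eps}[1]$, for all small $a$. By (P2), we can choose $q$ so that (iii) holds for $\Lc_a^{\alpha+\eps}[1,\Lambda]$, for all small $a$. This fixes $\gamma$.

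Lemma~\ref{L:recur} with $I=[\alpha,\alpha+\eps]$ now gives $\alpha_*$, $\Nc$ and $\mathsf M$. We may assume that $\Nc=(1/\lambda,\lambda)\times\Nc'$ with $1<\lambda\le2$. Fix $a\in\mathsf M$ small, and then $b\in\mathsf M$ with $b\le a/(200\Lambda)$.

\emph{A chain of lattices.} Let $\delta_0$ be the ratio of $\sigma_n$. After a translation by at most $\delta_0$, which is absorbed by $\zeta$, and since $-\Z^3=\Z^3$, we can write $\sigma_n(\Z^3)=g_0\Z^3$ with $g_0\in(0,\infty)\times SO(3)$. Consider sequences $g_0,\dots,g_J$ with
\[
g_{j+1}\in(b/a)\,g_j\,\Nc.
\]
For large $J$ we have $(\Nc')^J=SO(3)$, and the intervals $(b/a)^J(\lambda^{-J},\lambda^J)$ overlap for consecutive $J$. So for \emph{every} small enough $\delta$ there is such a sequence with $g_J=\delta\cdot\mathrm{id}$. Let $\delta_j$ be the ratio of $g_j$, and set $r_j=\delta_j/a$ and $r_{-1}=s$. Then $r_{j+1}\le r_j/(100\Lambda)$ for all $j\ge-1$, provided $n$ is large.

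\emph{Iteration.} Just before step $j\in\{0,\dots,J-1\}$, the model contains the loops of $g_j(\Lc_1^{\alpha_*})$ of diameter at most $r_{j-1}$ that lie in a neighbourhood of $U$. These are independent of its other members. Let $W$ consist of those with diameter at most $r_j$, and $\Pi$ of those with diameter in $(r_j,\Lambda r_j]$. Regard everything else as part of $\omega$. In the coordinates $ag_j^{-1}$, the scale $r_j$ becomes $1$, and the lattices $g_j\Z^3$ and $g_{j+1}\Z^3$ become $a\Z^3$ and $\sigma(b\Z^3)$ with $\sigma\in\Nc$. Lemmas~\ref{L:exchange} and~\ref{L:recur} therefore let us replace $W$ by loops of $g_{j+1}(\Lc_1^{\alpha_*})$ of diameter at most $r_j$.

After the last step, the original $\omega,A,B$ have been thickened by at most $2Lr_0$, which is less than $\zeta/4$ for large $n$. The other members lie in $U^{s}$ and form three independent families.
\begin{itemize}
\item Loops of $\Lc_\delta^{\alpha_*}[r_{J-1}]$. Here $\delta/r_{J-1}\le2b$ is small.
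\item The dusts created at the successive steps. The one from step $j$ has diameters between $4Lr_j$ and $12\Lambda r_j$, and is later thickened by at most $r_j$. These ranges are separated, so the union is a $C\beta$-dust for an absolute constant $C$.
\item For each $j$, loops of $g_j(\Lc_1^{\alpha_*})[r_j,r_{j-1}]$, each thickened by at most $\eta$ times its diameter. Indeed, a loop in $\Pi$ at step $j$ is thickened by at most $\eta r_j/2+2Lr_{j+1}\le\eta r_j$ in total, and a larger one by at most $2Lr_j\le\eta\Lambda r_j$.
\end{itemize}
Since $\delta_j/r_j=a$ is small, (P5) covers the third family by $\Sc^{\alpha_*}_{\eta_0}(r_{J-1},s;U^{2s})$ and a $C\beta$-dust. Proposition~\ref{P:absorb} now applies. Because $\alpha_*\le\alpha+\eps$, it bounds the initial connection probability by $\Theta_\delta$ with $2\eps$ in place of $\eps$. This holds for each large $n$ and all small $\delta$, which proves \eqref{E:dom}.
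\end{proof}

\subsection{M\"obius maps}

\begin{proposition}\label{P:mobius}
Let $\alpha<\alpha_c$, let $\psi$ be a M\"obius map, and let $\delta'_n\to0$ be positive. Then $(\psi(\Lc^\alpha_{\delta'_n}))$ is $\alpha$-dominated in every compact set $U$ that does not contain $\psi(\infty)$.
\end{proposition}

\begin{proof}
Call a sequence of soups \emph{almost straight} if it has the form $\chi_n\sigma_n(\Lc_1^\alpha)$, where the $\sigma_n$ are similarities with ratios tending to $0$ and the $\chi_n$ are M\"obius maps converging to the identity. On bounded sets, $\chi_n^{-1}$ moves points by $o(1)$. In a bounded set, the mass of loops whose diameter is within $o(1)$ of a given cutoff tends to $0$. So by Proposition~\ref{P:similar}, an almost straight sequence is $\alpha$-dominated in every bounded set.

Fix $\eps$, and choose $\beta,\eta$ as in the previous proof. By Proposition~\ref{P:sub}(a) and (P2), there are $L$ and $q$ such that every almost straight sequence $(Y_n)$ eventually satisfies (i) and (iii) of Lemma~\ref{L:exchange}, with $W=Y_n[1]$ and $\Pi=Y_n[1,\Lambda]$, at all $x\in B(1)$. This fixes $\gamma$. In the standard coupling, set
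\[
W=\big(r^{-1}\psi(\Lc^\alpha_{\delta'})\big)[1],\qquad\Pi=\big(r^{-1}\psi(\Lc^\alpha_{\delta'})\big)[1,\Lambda;r^{-1}U],\qquad W'=\big(r^{-1}\Lc^{\alpha+\eps}_{\delta}\big)[1].
\]
We claim that (i)--(iii) hold at all $x$ within distance $L$ of $r^{-1}U$, once $r$, $\delta/r$ and $\delta'/r$ are small enough. It suffices to check this along an arbitrary sequence in which these three parameters tend to $0$. Recentre at the point of $r^{-1}\delta\Z^3$ nearest to $x$. Since $\psi^{-1}$ is smooth and conformal near $U$, the recentred soups $r^{-1}\psi(\Lc^\alpha_{\delta'})$ form an almost straight sequence. This gives (i) and (iii). Proposition~\ref{P:follow}, with $R=2L+1$, $s=1$ and $w=\eta/2$, gives (ii).

Fix such an $r$, with $Lr\le\zeta/2$ and $12\Lambda r\le s$, and apply Lemma~\ref{L:exchange} once. It leaves loops of $\Lc_\delta^{\alpha+\eps}[r]$, a $\beta$-dust, and the loops of $\psi(\Lc^\alpha_{\delta'})[r,s;U]$, each thickened by at most $\eta$ times its diameter. By (P1) and (P3), the last family can be covered by $\Sc^\alpha_{\eta_0}(r,s;U^s)$ with probability tending to $1$ as $\delta'\to0$. Proposition~\ref{P:absorb} gives \eqref{E:dom} with $2\eps$ in place of $\eps$.
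\end{proof}

\section{Conformal invariance: Proof of Theorems~\ref{T:main} and~\ref{T:clusters}}

We will use Corollary~\ref{C:touch}(b) in the following form. For $\wp,\wp'\in\Lc$ and $\alpha<\alpha'$,
\begin{equation}\label{E:thin}
\lim_{w\to0}\limsup_{\delta\to0}\P\big(\wp_\delta^w\lr(\wp'_\delta)^w\inn\Lc_\delta^\alpha,\ T_\delta(\wp,\wp')>\alpha'\big)=0.
\end{equation}
Indeed, for $d$ small, with high probability both partners belong to $\Lc_\delta^{1/d}[d,\infty;B(1/d)]$, whose size is tight. Condition on this family and on $\Lc^\alpha_\delta$. The loops of diameter at most $d$ with labels in $(\alpha,\alpha']$ are independent of them, and we apply the corollary to every pair in the family. The same argument works for $\delta=0$.

\begin{lemma}\label{L:key}
Let $\psi$ be a M\"obius map and let $\delta_n,\delta_n'\to0$ be positive. Let $Y_n$ have the law of the labelled soup $\psi(\Lc_{\delta'_n})$. Consider couplings in which both $Y_n$ and $\Lc_{\delta_n}$ converge to $\Lc$ in probability. Let $T'_n$ be the connection threshold, in $Y_n$, of the partners of $\wp$ and $\wp'$. Then for $\alpha<\alpha_c$ and $\alpha'>\alpha$,
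\[
\P\big(T'_n<\alpha,\ T_{\delta_n}(\wp,\wp')>\alpha'\big)\longrightarrow0.
\]
\end{lemma}

\begin{proof}
Almost surely, $\psi^{-1}\wp$ is bounded and avoids $\psi^{-1}(\infty)$. Apply Proposition~\ref{P:sub}(b) around that point and, after scaling, around infinity. For each $\gamma>0$ we obtain a compact set $U\not\ni\psi(\infty)$ with the following property for large $n$. With probability at least $1-\gamma$, all clusters of $Y_n^\alpha$ that meet the partner of $\wp$ lie in $U$.

Let $\alpha''\in(\alpha,\alpha')$ and $w>0$. By Propositions~\ref{P:mobius} and~\ref{P:follow}, with $s=\diam U$, the soup $\Lc^{\alpha''}_{\delta_n}$ $\frac w2$-follows $Y_n^\alpha[U]$ with probability tending to $1$. The partners of a given loop in the two soups become close to each other. So, outside an event of probability $\gamma+o(1)$, $T'_n<\alpha$ implies $\wp_{\delta_n}^w\lr(\wp'_{\delta_n})^w$ in $\Lc^{\alpha''}_{\delta_n}$. Conclude by \eqref{E:thin}.
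\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Fix $\wp,\wp'$ and write $T_\delta=T_\delta(\wp,\wp')$. If $\alpha>\alpha_c$, then by (P4) any fixed ball meets the unique infinite cluster of $\Lc^\alpha_\delta$ with probability tending to $1$. Applying this to a fine finite grid of balls, and using \eqref{E:thin}, we see that $\P(T_\delta>\alpha')\to0$ for every $\alpha'>\alpha_c$.

Take two sequences of lattice soups that both converge to $\Lc$ in probability, with thresholds $T_{\delta_n}$ and $T'_{\delta'_n}$. Apply Lemma~\ref{L:key} with $\psi=\mathrm{id}$, in both directions, for $\alpha,\alpha'$ in a fine finite grid. Together with the previous paragraph, this shows that
\begin{equation}\label{E:cauchy}
T_{\delta_n}-T'_{\delta'_n}\longrightarrow0\qquad\text{in probability.}
\end{equation}
Truncate the thresholds at $\alpha_c+1$, and take the two soups conditionally independent given $\Lc$. By \eqref{E:cauchy} and Jensen's inequality, $T_\delta-\E[T_\delta\mid\Lc]\to0$ in $L^1$, and $\E[T_\delta\mid\Lc]$ is Cauchy in $L^1$. So $T_\delta$ converges in probability to a measurable function $T(\wp,\wp';\Lc)\le\alpha_c$. By \eqref{E:cauchy} again, this function does not depend on the coupling.

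Let $\psi$ be a M\"obius map. By (P1), $\psi^{-1}\Lc$ is a Brownian loop soup. Take lattice soups converging to it, and let $Y_n$ be their images under $\psi$. Then $Y_n\to\Lc$, the loops near the poles being negligible by (P2). By what we have just proved, $T'_n\to T(\psi^{-1}\wp,\psi^{-1}\wp';\psi^{-1}\Lc)$. Lemma~\ref{L:key} and the bound $T\le\alpha_c$ give
\[
T(\wp,\wp';\Lc)\le T(\psi^{-1}\wp,\psi^{-1}\wp';\psi^{-1}\Lc)\qquad\text{almost surely.}
\]
The same inequality, for the map $\psi^{-1}$ and the soup $\psi^{-1}\Lc$, is the reverse one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:clusters}]
Since $\alpha\notin\Ec$, the indicator of $\{\wp_\delta\lr\wp'_\delta\inn\Lc_\delta^\alpha\}$ converges in probability to the indicator of $\{T(\wp,\wp')\le\alpha\}$. The latter relation is therefore an equivalence relation on $\Lc^\alpha$. Moreover, for all $\kappa',R>0$, the loops of $\Lc_\delta^\alpha[\kappa',\infty;B(R)]$ converge together with their partition into clusters. Proposition~\ref{P:sub}(b) then shows that the classes are bounded. M\"obius invariance follows from (P1) and Theorem~\ref{T:main}.

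Fix $\rho,\gamma\in(0,1)$. By Proposition~\ref{P:sub} there are $R$ and $\kappa$ such that, for small $\delta$, two things hold with probability at least $1-\gamma$. Every cluster that meets $B(2/\rho)$ lies in $B(R)$, and no cluster of $\Lc_\delta^\alpha[\kappa]$ that meets $B(R)$ has diameter above $\rho/3$. On this event, each cluster that meets $B(2/\rho)$ either has diameter at most $\rho/3$, or lies within distance $\rho/3$ of the union of its loops of diameter larger than $\kappa$. Letting $\delta\to0$ and then $\kappa'\to0$, the same holds for the classes with probability at least $1-\gamma$. Matching clusters with classes through their loops of diameter larger than $\kappa$ gives the result.
\end{proof}

\section{Brownian clusters: Proof of Theorem~\ref{T:brownian}}

Suppose $\wp\lr\wp'$ in $\Lc^\alpha$. For small $\delta$, the partners of the finitely many loops of a connecting chain again form a chain once they are thickened by any fixed amount. The argument for \eqref{E:thin}, with all these loops among the sets $K_i$ of Corollary~\ref{C:touch}(b), gives $T(\wp,\wp')\le\alpha$. Hence $T\le T_0$.

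Now assume that $\Ec\cap(0,\alpha_1)=\varnothing$, and fix $\alpha<\alpha_1$. We repeat the iteration of Proposition~\ref{P:similar}. This time we keep the lattice and gradually lower the intensity of the small loops to zero.

\begin{lemma}\label{L:continuity}
Let $L\ge10$, $\eta,\gamma\in(0,1)$ and $\theta\in[0,\alpha]$. There is $h>0$ such that the following holds for all small $\delta$. If $\theta_-\le\theta_+$ lie in $[\theta-h,\theta+h]\cap[0,\alpha]$, then $W=\Lc_\delta^{\theta_+}[1]$ and $W'=\Lc_\delta^{\theta_-}[1]$ satisfy Lemma~\ref{L:exchange}(ii) at every $x$.
\end{lemma}

\begin{proof}
By lattice translation invariance we may take $|x|\le\delta$. Let $G$ be the event that no cluster of $\Lc_\delta^\alpha[\kappa]$ meeting $B(4L)$ has diameter above $\eta/8$. By Proposition~\ref{P:sub}(a), we can choose $\kappa$ so that $\P(G)\ge1-\gamma/2$ for small $\delta$. Call a loop \emph{central} if it lies in $B(x,2L)$ and has diameter in $(\kappa,1]$. With probability $1-O(h)$, no central loop has its label in $(\theta_-,\theta_+]$.

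Suppose that this and $G$ hold, and that the event in (ii) occurs, with witnesses $y,z$. Their cluster contains central loops within distance $\eta/8$ of $y$ and of $z$. These two loops belong to $W'$ and are not connected in $W'[B(x,3L)]$. Therefore the following event $H$ occurs: $G$ holds, and two central loops of $W$ are connected in $W[B(x,2L)]$, but not by $W'[\kappa]$ together with the central loops of $W'$.

Let $H'$ be the event that every loop of $\Lc_\delta^\alpha[\kappa,\infty]$ that meets $B(x,3L)$ is central. It is independent of $H$, and by (P2) it has probability at least $c(\kappa)>0$. On $H\cap H'$ the two loops are not connected in $\Lc_\delta^{\theta_-}$, so their threshold lies in $[\theta_-,\theta_+]$. By Theorem~\ref{T:main},
\[
c(\kappa)\limsup_{\delta\to0}\P(H)\le\P\big(\exists\,\wp,\wp'\in\Lc^{\theta+h}[\kappa/2,2;B(3L)]:\ |T(\wp,\wp')-\theta|\le h\big),
\]
uniformly in $\theta_\pm$. The right side tends to $0$ with $h$. For $\theta>0$ this is because $\theta\notin\Ec$. For $\theta=0$ it is because there are no such loops with probability $1-O(h)$.
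\end{proof}

Fix $\eps>0$ small, and choose $\beta,\eta,L,q,\gamma$ as in the proof of Proposition~\ref{P:similar}. By Lemma~\ref{L:continuity} and the compactness of $[0,\alpha]$, there are intensities $\alpha=\theta_0>\theta_1>\dots>\theta_J=0$ such that each consecutive pair satisfies (ii) for all small meshes. Fix scales $r_0>\dots>r_{J-1}$, with $r_0$ small and $r_{j+1}\le r_j/(100\Lambda)$.

For small $\delta$, apply Lemma~\ref{L:exchange} at each scale $r_j$ in turn, replacing $\Lc_\delta^{\theta_j}[r_j]$ by $\Lc_\delta^{\theta_{j+1}}[r_j]$. The bookkeeping is as in Proposition~\ref{P:similar}. After the last step no loop of diameter at most $r_{J-1}$ is left. By (P5), what remains besides $\omega,A,B$ is covered by $\Sc^\alpha_{\eta_0}(r_{J-1},s;U^{2s})$ and a $\beta_0$-dust. We can therefore apply Proposition~\ref{P:absorb} with mesh $0$. This shows that $(\Lc^\alpha_{\delta_n})$ is Brownian $\alpha$-dominated in every bounded set, for every sequence $\delta_n\downarrow0$.

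The proof of Lemma~\ref{L:key} now applies with $\psi=\mathrm{id}$ and with $\Lc$ in place of $\Lc_{\delta_n}$, using the Brownian cases of Proposition~\ref{P:follow} and \eqref{E:thin}. It shows that, almost surely, $T<\alpha$ implies $T_0\le\alpha$. Since $\alpha<\alpha_1$ was arbitrary and $T\le T_0$, we get $T\wedge\alpha_1=T_0\wedge\alpha_1$.

Finally, let $\alpha\in(0,\alpha_1)$ and $\wp,\wp'\in\Lc^\alpha$. If $T(\wp,\wp')\le\alpha$, then almost surely $T_0(\wp,\wp')=T(\wp,\wp')<\alpha$, so $\wp\lr\wp'$ in $\Lc^\alpha$. The converse follows from $T\le T_0$. \qed

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{DKKMO20}\small

\bibitem[AG91]{AG91} M. Aizenman and G. Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Stat. Phys.} 63 (1991), 817--835.

\bibitem[BCL16]{BCL16} T. van de Brug, F. Camia and M. Lis. Random walk loop soups and conformal loop ensembles. \emph{Probab. Theory Relat. Fields} 166 (2016), 553--584.

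\bibitem[CD25]{CD25} Z. Cai and J. Ding. On the gap between cluster dimensions of loop soups on $\R^3$ and the metric graph of $\Z^3$. arXiv:2510.20526.

\bibitem[CD26]{CD26} Z. Cai and J. Ding. Scaling limit of critical loop soup clusters in three, four, and five dimensions. arXiv:2609.08702.

\bibitem[CS16]{CS16} Y. Chang and A. Sapozhnikov. Phase transition in loop percolation. \emph{Probab. Theory Relat. Fields} 164 (2016), 979--1025.

\bibitem[DKKMO20]{DKKMO20} H. Duminil-Copin, K. K. Kozlowski, D. Krachun, I. Manolescu and M. Oulamara. Rotational invariance in critical planar lattice models. arXiv:2012.11672.

\bibitem[DPRZ00]{DPRZ00} A. Dembo, Y. Peres, J. Rosen and O. Zeitouni. Thick points for spatial Brownian motion: multifractal analysis of occupation measure. \emph{Ann. Probab.} 28 (2000), 1--35.

\bibitem[Gao26]{Gao26} Y. Gao. On loop-soup clusters in three dimensions and higher. arXiv:2610.38510.

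\bibitem[GM90]{GM90} G. R. Grimmett and J. M. Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. R. Soc. Lond. A} 430 (1990), 439--457.

\bibitem[HP]{HP} C. Houdr\'e and N. Privault. Surface measures and related functional inequalities on configuration spaces. arXiv:2103.11546.

\bibitem[JL26]{JL26} A. Jego and T. Lupu. Three-dimensional Brownian loop soup clusters. arXiv:2601.04840.

\bibitem[Koz07]{Koz07} G. Kozma. The scaling limit of loop-erased random walk in three dimensions. \emph{Acta Math.} 199 (2007), 29--152.

\bibitem[LJL13]{LJL13} Y. Le Jan and S. Lemaire. Markovian loop clusters on graphs. \emph{Illinois J. Math.} 57 (2013), 525--558.

\bibitem[LP18]{LP18} G. Last and M. Penrose. \emph{Lectures on the Poisson process}. Cambridge University Press, 2018.

\bibitem[LSS97]{LSS97} T. M. Liggett, R. H. Schonmann and A. M. Stacey. Domination by product measures. \emph{Ann. Probab.} 25 (1997), 71--95.

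\bibitem[LTF07]{LTF07} G. F. Lawler and J. A. Trujillo Ferreras. Random walk loop soup. \emph{Trans. Amer. Math. Soc.} 359 (2007), 767--787.

\bibitem[Lup16]{Lup16} T. Lupu. From loop clusters and random interlacements to the free field. \emph{Ann. Probab.} 44 (2016), 2117--2146.

\bibitem[Lup19]{Lup19} T. Lupu. Convergence of the two-dimensional random walk loop-soup clusters to CLE. \emph{J. Eur. Math. Soc.} 21 (2019), 1201--1227.

\bibitem[LW04]{LW04} G. F. Lawler and W. Werner. The Brownian loop soup. \emph{Probab. Theory Relat. Fields} 128 (2004), 565--588.

\bibitem[Mar74]{Mar74} G. A. Margulis. Probabilistic characteristics of graphs with large connectivity. \emph{Probl. Peredachi Inf.} 10 (1974), 101--108.

\bibitem[Qia26]{Qia26} W. Qian. Coupling Brownian loop soups and random walk loop soups at all polynomial scales. arXiv:2601.02992.

\bibitem[SS18]{SS18} A. Sapozhnikov and D. Shiraishi. On Brownian motion, simple paths, and loops. \emph{Probab. Theory Relat. Fields} 172 (2018), 615--662.

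\bibitem[Tal93]{Tal93} M. Talagrand. Isoperimetry, logarithmic Sobolev inequalities on the discrete cube, and Margulis' graph connectivity theorem. \emph{Geom. Funct. Anal.} 3 (1993), 295--314.

\bibitem[Wer21]{Wer21} W. Werner. On clusters of Brownian loops in $d$ dimensions. In \emph{In and Out of Equilibrium 3: Celebrating Vladas Sidoravicius}, 797--817. Birkh\"auser, 2021.

\end{thebibliography}
\end{document}
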